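\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\def\cH{\mathcal{H}_{(d)}}
\def\cL{\mathcal{L}}
\def\IC{\mathbb{C}}
\def\IP{\mathbb{P}}
\def\IE{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Newton steps along a path]{Newton steps along a path: the sharp exponent of the degree and a local condition metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a path of (system, zero) pairs of degree $D$ and condition length $\cL$ can be followed in $O(1+D^{1/2}\cL)$ projective Newton steps, and that the exponent $1/2$ is optimal. The previous exponent was $3/2$. The bound comes from a new length, defined by the expansion of the system near its zero. With a norm adapted to the Jacobian, this length shows that the linear homotopy between random systems of $n$ equations of equal degree takes $O(n\log^2 n)$ steps on average, whatever the degree.
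\end{abstract}
\maketitle

\section{Introduction}

\noindent Homotopy methods solve $n$ homogeneous polynomial equations by following a path of (system, zero) pairs with Newton's method. Shub and Smale \cite{BezI} bounded the number of steps in terms of the worst condition number on the path. Shub \cite{BezVI} improved the bound to $CD^{3/2}\cL$, where $D$ is the largest degree and $\cL$ is the length of the path in the condition metric. Explicit step size rules with this bound are given in \cite{Beltran}, \cite{DMS}. For the linear homotopy from the random starting pair of Beltr\'an and Pardo \cite{BP}, it yields $O(nD^{3/2}N^{1/2})$ steps on average \cite{ABBCS}, where $N$ is the number of coefficients. Cucker, Erg\"ur and Tonelli-Cueto \cite{CET} reach $O(n^3D\log(eD))$ steps with a rule that uses the sup norm, for which no efficient general algorithm is known. Lairez \cite{Lairez} reaches $O(n^4D^2)$ efficiently computable steps by replacing line segments with rigid paths.

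The main result of this paper, Theorem \ref{Main}, is an explicit step size rule whose number of steps is bounded by a local length. One form of this length is $O(D^{1/2}\cL)$. Theorem \ref{Sharp} shows that this is optimal for every $n$ and every list of degrees with $D\ge2$, however the steps are placed. A second form measures tangent vectors with the square root of the Jacobian. For equations of degrees $d_1,\dots,d_n$ it follows the linear homotopy in
$$O(\Gamma\log^2(2n))\quad\text{steps on average},\qquad \Gamma=\Bigl(\sum d_i\Bigr)^{1/2}\Bigl(\sum 1/d_i\Bigr)^{1/2},$$
by Theorem \ref{Average}. We have $\Gamma=n$ for equal degrees and $\Gamma\le nD^{1/2}$ always, so this improves all the averages above. Proposition \ref{Lower} shows that, for degrees at least $2$, no other Hermitian norm could save more than the logarithmic factor in our length.

Our invariant $\gamma$ is a variant of Smale's, with Frobenius norms as in \cite{Lairez}. Step sizes based on $\gamma$ appear in \cite{HL}, and Lairez suggested that they might give results like his for traditional paths. Norms and coordinates that move with the point are used by Malajovich for sparse systems \cite{Mal1}, \cite{Mal2}. Linear preconditioning of equations and variables is studied in \cite{DET}, and a length bound for interval tracking is proved in \cite{Lee}. The averaging follows the scheme of \cite{BP}, \cite{ABBCS}.

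\section{Definitions and Theorems}

\noindent Let $\cH$ be the space of systems $f=(f_1,\dots,f_n)$ of homogeneous polynomials of degrees $d_1,\dots,d_n$ on $\IC^{n+1}$, with the Bombieri--Weyl norm. Put $D=\max d_i$ and $\Delta=\operatorname{diag}(d_i)$. Points of $\IP(\IC^{n+1})$ are represented by unit vectors, $[y]$ is the class of $y\neq0$, and $d(\cdot,\cdot)$ is the angle. The pair $(g,x)$ is \emph{regular} if
$$A=A(g,x)=\Delta^{-1/2}Dg(x)|_{x^\perp}$$
is invertible. Its condition number is $\mu(g,x)=\|g\|\,\|A^{-1}\|$, written $\mu_{norm}$ in \cite{BezVI}. A \emph{path} is a $C^1$ family $(f_t,\zeta_t)$, $t_0\le t\le t_1$, of regular pairs with $f_t(\zeta_t)=0$. Its \emph{condition length} is
$$\cL=\int_{t_0}^{t_1}\mu(f_t,\zeta_t)\bigl(\|\dot f_t\|^2+\|\dot\zeta_t\|^2\bigr)^{1/2}dt,$$
with both speeds measured in projective space. The projective Newton map is $N_g(x)=[x-(Dg(x)|_{x^\perp})^{-1}g(x)]$. We call $x$ an \emph{approximate zero} of $g$ with associated zero $\zeta$ if $d(N_g^i(x),\zeta)\le2^{1-2^i}d(x,\zeta)$ for all $i\ge1$. All constants, including those in $O(\cdot)$, are absolute. We do not try to make them small.

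For matrices, $\|\cdot\|$ is the operator norm. A homogeneous polynomial map $P$ of degree $j$ on $\IC^n$ is a symmetric $j$-linear map. Its Frobenius norm $\|P\|_F$ is its Bombieri--Weyl norm. For a power series $P=\sum P_j$, split by degree, put $|P|_r=\sum\|P_j\|_Fr^j$. Symmetrization does not increase Frobenius norms. So if $P$ is homogeneous of degree $j$, $B$ and $M$ are matrices and $\ell$ is a linear form, then
\begin{equation}\label{norms}
\begin{gathered}
\|BP\|_F\le\|B\|\|P\|_F,\qquad \|\ell P\|_F\le\|\ell\|\|P\|_F,\\
|P(b+M\,\cdot)|_r\le\|P\|_F(\|b\|+r\|M\|)^j,\qquad \|DP(b)\|_F\le j\|P\|_F\|b\|^{j-1}.
\end{gathered}
\end{equation}
If $J:\IC^n\to x^\perp$ is an isometry and $h\in\cH$, unitary invariance gives
\begin{equation}\label{weyl}
h_i(x+Jw)=\sum_j\binom{d_i}{j}^{1/2}p_{ij}(w),\qquad \|h\|^2=\sum_{i,j}\|p_{ij}\|_F^2,
\end{equation}
with $p_{ij}$ homogeneous of degree $j$.

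A \emph{frame} at $x$ is a linear isomorphism $R:\IC^n\to x^\perp$. For a regular pair $(g,x)$ and $h\in\cH$ put
$$L=(Dg(x)R)^{-1},\quad E=L\Delta L^{-1},\quad G(w)=Lg(x+Rw),\quad H(w)=Lh(x+Rw).$$
We call $G$ and $H$ the \emph{expansions} of $g$ and $h$. Note that $G_1=I$. Since $E$ is similar to $\Delta$, we have $\|E\|\ge1$ and $\|E\|_F\ge n^{1/2}$. Define
\begin{equation}\label{gamma}
\gamma(g,x,R)=\max\Bigl\{2D^{1/2}\|R\|_F,\ \|R\|\,\|E\|_F^{1/2},\ \max_{j\ge2}\|G_j\|_F^{1/(j-1)}\Bigr\}.
\end{equation}
Replacing $R$ by $sR$, $s>0$, multiplies $H_j$ by $s^{j-1}$ and $\gamma$ by $s$. Replacing $R$ by $RT$ changes $G$ to $T^{-1}G\circ T$ and $E$ to $T^{-1}ET$, so
\begin{equation}\label{shape}
\gamma(g,x,RT)\le\|T\|^2\|T^{-1}\|\,\gamma(g,x,R).
\end{equation}

We use two kinds of frames. With $J$ an isometry, $s>0$ and $|A|=(A^*A)^{1/2}$, the frame $sJ$ is \emph{round} and the frame $s|A|^{-1/2}J$ is \emph{balanced}. Fix either kind. A frame of that kind is \emph{normalized} if $\gamma=1$. It is unique up to the choice of $J$. In a normalized frame put
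$$\alpha(g,x)=\|G_0\|,\qquad \varphi(g,x;h)=\Bigl(\sum_{j\ge0}j!\,\|H_j\|_F^2\Bigr)^{1/2}.$$
These depend neither on $J$ nor on the phase of $x$, and they are unchanged if $g$ and $h$ are multiplied by the same scalar. The Hermitian norm $\varphi(g,x;\cdot)$ varies continuously with $(g,x)$. It is our local condition metric. By Cauchy--Schwarz,
\begin{equation}\label{fock}
|H|_r\le e^{r^2/2}\varphi(g,x;h).
\end{equation}

We first study how the normalized frame varies. Given a frame $R$ at $x$ and $b\in\IC^n$, let $v=Rb$ and $\lambda=(1+\|v\|^2)^{1/2}$. The \emph{rotation} defined by $(x,R,b)$ is the unitary map $Q$ that sends $x$ to $(x+v)/\lambda$, sends $v$ to $(v-\|v\|^2x)/\lambda$, and fixes the vectors orthogonal to both. Then $QR$ is a frame at $Qx$, and the rotation defined by $(Qx,QR,-b)$ is $Q^{-1}$. Checking the cases $Rw\in\IC v$ and $Rw\perp v$ gives
\begin{equation}\label{rot}
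\begin{gathered}
\lambda Q(x+Rw)=(1+\ell(w))x+R(b+Mw),\\
\ell(w)=-\langle Rw,v\rangle,\qquad Mw=\lambda w+\frac{\ell(w)}{1+\lambda}\,b.
\end{gathered}
\end{equation}
Suppose $\gamma\le1$ and $\|b\|\le1/10$. Then $\|R\|^2\le1/\|E\|_F$ and $\lambda-1\le\|b\|^2/(2\|E\|_F)$. Hence
\begin{equation}\label{small}
\|\ell\|\le\|b\|/\|E\|_F,\qquad\|M-I\|_F\le\|b\|^2,\qquad\|\lambda^{-E}-I\|_F\le\|b\|^2.
\end{equation}

\begin{lemma}\label{Rotation}
Let $(g,x)$ be regular, $R$ any frame and $\gamma=\gamma(g,x,R)$.

{\rm(a)} If $\gamma\le1$, $\|b\|\le1/10$, $r\ge1/4$ and $r\|b\|\le1/10$, then for every $h$
$$|Lh(Q(x+R\,\cdot))|_r\le2|H|_{2r}.$$

{\rm(b)} There is $c_0>0$ such that, if $\gamma\|G_0\|\le1$ and $\gamma\|b\|\le c_0$, then $(g,Qx)$ is regular and
$$\|L\,Dg(Qx)QR-I\|_F=O(\gamma\|b\|),\qquad\gamma(g,Qx,QR)=O(\gamma).$$
\end{lemma}

\begin{proof}
For a polynomial map $P$ define the power series
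$$P^b(w)=\lambda^{-E}\sum_j(1+\ell(w))^{E-jI}P_j(b+Mw).$$
By (\ref{rot}) and homogeneity, $Lh(Q(x+Rw))=H^b(w)$. Put $y=r\|\ell\|\le1/(10\|E\|)$. The binomial series and (\ref{norms}) give
$$|P^b|_r\le\|\lambda^{-E}\|\sum_j(1-y)^{-\|E\|-j}\|P_j\|_F(\|b\|+r\|M\|)^j.$$
Here $(1-y)^{-\|E\|}\le10/9$ and $(\|b\|+r\|M\|)/(1-y)\le2r$. So $|P^b|_r\le2|P|_{2r}$ for every $P$, which proves (a).

For (b), rescale $R$ and $b$ so that $\gamma=1$. The linear term of $G^b$ is
$$B=L\,Dg(Qx)QR=\lambda^{-E}\bigl(DG(b)M+(EG(b)-DG(b)b)\,\ell\bigr).$$
By (\ref{norms}), $\|G(b)\|\le2$ and $\|DG(b)-I\|_F=O(\|b\|)$. With (\ref{small}) this gives $\|B-I\|_F=O(\|b\|)$. Choose $c_0\le1/10$ so that this is at most $1/2$.

Next, $|(G-\id)^b|_{1/4}\le2|G-\id|_{1/2}\le3$. In
$$\id^b(w)=\lambda^{-E}\sum_{l\ge0}\binom{E-I}{l}\ell(w)^l(b+Mw)$$
the term $l=0$ has degree at most one. For $l\ge1$ we have $\|\binom{E-I}{l}\|_F\|\ell\|^l\le(l+1)\|b\|^l$, because $\|E-I\|_F\|\ell\|\le2\|b\|$ and $\|\ell\|\le\|b\|$. Hence $\|G^b_j\|_F=O(4^j)$ for $j\ge2$. In the frame $QR$ the expansion of $g$ is $B^{-1}G^b$, and $E$ becomes $B^{-1}EB$. So every quantity in (\ref{gamma}) is $O(1)$.
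\end{proof}

The next lemma is a relative form of the Araki--Yamagami inequality \cite{AY}, and uses the same entrywise comparison.

\begin{lemma}\label{Polar}
Let $A,A'$ be invertible with $\bigl\||A^*|^{-1/2}(A'-A)|A|^{-1/2}\bigr\|_F\le1/4$. Then $|A|^{1/2}|A'|^{-1/2}$ and its inverse have norm at most $2$.
\end{lemma}

\begin{proof}
Let $W=\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$, so that $|W|=\operatorname{diag}(|A^*|,|A|)$. Define $W'$ likewise and put $Y=|W|^{1/2}|W'|^{-1/2}$. Let $u,u'$ be eigenvectors of $W,W'$ with eigenvalues $a,a'$. Then
$$\langle(|W'|-|W|)u',u\rangle=(|a'|-|a|)\langle u',u\rangle,\qquad\langle(W'-W)u',u\rangle=(a'-a)\langle u',u\rangle.$$
Comparing entries in the two eigenbases, we get
\begin{align*}
\|(Y^*)^{-1}-Y\|_F&=\bigl\||W|^{-1/2}(|W'|-|W|)|W'|^{-1/2}\bigr\|_F\\
&\le\bigl\||W|^{-1/2}(W'-W)|W|^{-1/2}\,Y\bigr\|_F\le\|Y\|/2.
\end{align*}
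So each singular value $y$ of $Y$ satisfies $|y-1/y|\le\|Y\|/2$. Taking the largest gives $\|Y\|\le\sqrt2$. Taking the smallest then gives $y\ge1/\sqrt2$. The matrix in the statement is a diagonal block of the block diagonal matrix $Y$.
\end{proof}

\begin{theorem}\label{Variation}
There are $c\in(0,1/10]$ and $K\ge2$ with the following property. Let $R$ be a normalized frame of $(g,x)$, and suppose that $\alpha(g,x)$, $|H|_1$ and $\|b\|$ are at most $c$. Put $g'=g+h$ and $x'=Qx$. Then $(g',x')$ is regular and has a normalized frame $R'=QRT$ for which, with $L'=(Dg'(x')R')^{-1}$,
$$\|T^{\pm1}\|\le K,\qquad\|(L'L^{-1})^{\pm1}\|\le K.$$
\end{theorem}

\begin{proof}
Write $a\asymp1$ if $a$ and $1/a$ are $O(1)$. We take $c$ small enough at each stage.

First change only the system. For the pair $(g',x)$, the expansion of $g'$ is $(I+H_1)^{-1}(G+H)$, and $E$ is conjugated by $I+H_1$. Each quantity in (\ref{gamma}) stays $O(1)$, and one that was equal to $1$ stays above $1/2$. So $\gamma(g',x,R)\asymp1$. The constant term is $O(c)$.

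Next move the point. Put $B=L\,Dg'(x')QR$. Lemma \ref{Rotation}(b) for $(g',x)$ gives $\|B-I\|_F=O(c)$ and $\gamma(g',x',QR)=O(1)$. In the frame $QR$ the constant term of $g'$ is $B^{-1}\lambda^{-E}(G+H)(b)=O(c)$. So Lemma \ref{Rotation}(b) also applies to $(g',x')$, the frame $QR$ and the vector $-b$. It gives $\gamma(g',x,R)=O(\gamma(g',x',QR))$. Hence $\gamma(g',x',QR)\asymp1$.

If $R$ is round, so is $QR$, and we put $T_0=I$. If $R=s|A|^{-1/2}J$, let $A'=A(g',x')Q|_{x^\perp}$. Then $B-I=(AR)^{-1}(A'-A)R$. By the polar decomposition of $A$, this has the same Frobenius norm as $|A^*|^{-1/2}(A'-A)|A|^{-1/2}$. By Lemma \ref{Polar}, $T_0=J^*|A|^{1/2}|A'|^{-1/2}J$ satisfies $\|T_0^{\pm1}\|\le2$. The frame $QRT_0=sQ|A'|^{-1/2}J$ is balanced for $(g',x')$.

In both cases $\gamma'=\gamma(g',x',QRT_0)\asymp1$ by (\ref{shape}). Take $T=T_0/\gamma'$, and note that $L'=T^{-1}B^{-1}L$.
\end{proof}

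From now on $\delta=c/(100K^2)$.

\begin{lemma}\label{Zero}
Let $R$ be a normalized frame of $(g,x)$, with $\alpha(g,x)\le\delta$ and $|H|_1\le\delta$. Put $P=G+H$. Then $P$ has exactly one zero $w_*$ in the ball $\|w\|\le1/10$, and $N_{g+h}(x)=[x+Rw_1]$ with $w_1=-P_1^{-1}P_0$. Moreover
$$\|w_*\|,\ \|w_1\|\le\tfrac43\|P_0\|\le3\delta,\qquad\|P(w_1)\|\le2\|P_0\|^2.$$
\end{lemma}

\begin{proof}
On the ball, $\|DP-I\|\le\delta+\sum_{j\ge2}j10^{1-j}\le1/4$, and $\|P_0\|\le2\delta$. So $w\mapsto w-P(w)$ is a $1/4$-contraction of the ball into itself. This gives $w_*$ and its bound. The formula for $N_{g+h}(x)$ is the definition, and $\|P_1^{-1}\|\le1/(1-\delta)$. Finally $P(w_1)=\sum_{j\ge2}P_j(w_1)$ with $\|P_j\|_F\le1+\delta$.
\end{proof}

We say that $x$ is \emph{close} to the zero $\zeta$ of $g$ if $(g,x)$ is regular, $\alpha(g,x)\le\delta$, and $\zeta=[x+Rw]$ with $R$ normalized and $\|w\|\le1/10$.

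\begin{proposition}\label{Step}
In the situation of Lemma \ref{Zero}, $x'=N_{g+h}(x)$ is close to the zero $[x+Rw_*]$ of $g+h$, and $\alpha(g+h,x')\le4K\|P_0\|^2$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{Variation} with $b=w_1$. Then
$$\alpha(g+h,x')=\|L'L^{-1}\lambda^{-E}P(w_1)\|\le4K\|P_0\|^2\le\delta.$$
Let $w$ solve $Mw-\ell(w)w_*=w_*-w_1$. By (\ref{small}), $\|w\|\le12\delta$. By (\ref{rot}),
$$[x+Rw_*]=[Q(x+Rw)]=[x'+R'T^{-1}w],$$
and $\|T^{-1}w\|\le12K\delta\le1/10$.
\end{proof}

\begin{theorem}[Approximate zeros]\label{Approx}
Let $\zeta$ be a regular zero of $g$. Let $R$ be a normalized frame of $(g,\zeta)$ and $\kappa=\|R\|\|R^{-1}\|$.

{\rm(a)} If $\|b\|\le\delta/(4K)$, then $[\zeta+Rb]$ is close to $\zeta$.

{\rm(b)} If $x$ is close to $\zeta$ and $m\ge\log_2\log_2(2\kappa)$, then $N_g^m(x)$ is an approximate zero of $g$ with associated zero $\zeta$. For round frames we may take $m=0$.
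\end{theorem}

\begin{proof}
For (a), apply Theorem \ref{Variation} with $h=0$, and put $x=Q\zeta$. Then $\alpha(g,x)\le K\|\lambda^{-E}G(b)\|\le4K\|b\|$, and $\zeta=[x-R'T^{-1}b]$.

For (b), let $x_i=N_g^i(x)$ and $a_i=8K^2\alpha(g,x_i)$. By Proposition \ref{Step}, each $x_i$ is close to $\zeta$ and $a_{i+1}\le a_i^2$. Since $a_0\le1/2$, we get $a_i\le2^{-2^i}$.

Use the notation of Lemma \ref{Zero} at $x_i$, with $h=0$ and frame $R_i$. Theorem \ref{Variation} with $b=w_*$ gives $\|R_i\|\|R_i^{-1}\|\le K^2\kappa$. Also
$$\|w_1-w_*\|=\Bigl\|\sum_{j\ge2}G_j(w_*)\Bigr\|\le2\|w_*\|^2\le4\alpha(g,x_i)\|w_*\|.$$
The map $u\mapsto[x_i+u]$ is $1$-Lipschitz on $x_i^\perp$, and $\|R_iw_*\|=\tan d(x_i,\zeta)\le2d(x_i,\zeta)$. Therefore
$$d(x_{i+1},\zeta)\le\|R_i(w_1-w_*)\|\le\kappa a_i\,d(x_i,\zeta).$$
Now $\kappa a_{m+i}\le\kappa(2\kappa)^{-2^i}\le2^{-2^i}$. Multiplying these inequalities proves (b).
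\end{proof}

We can now state the step size rule. Let $S_0=t_0$, and let $x_0$ be close to the zero $\zeta_{t_0}$ of $f_{t_0}$. Given $S_{i-1}<t_1$ and $x_{i-1}$, take $R$ and $L$ from a normalized frame of $(f_{S_{i-1}},x_{i-1})$. Let $S_i$ be the least $t\in(S_{i-1},t_1]$ with
\begin{equation}\label{rule}
\bigl|L(f_t-f_{S_{i-1}})(x_{i-1}+R\,\cdot)\bigr|_1=\delta,
\end{equation}
or $t_1$ if there is none. Put $x_i=N_{f_{S_i}}(x_{i-1})$. The rule does not use the exact zeros.

\begin{theorem}[Main Theorem]\label{Main}
There are constants $C,c_1>0$ such that the following holds for every path $(f_t,\zeta_t)$.

{\rm(a)} With either kind of frame, each $x_i$ is close to the zero $\zeta_{S_i}$ of $f_{S_i}$, and $S_k=t_1$ for some
$$k\le1+C\int_{t_0}^{t_1}\varphi(f_t,\zeta_t;\dot f_t)\,dt.$$

{\rm(b)} Use round frames, and scale the path so that $\|f_t\|=1$ and $\langle\dot f_t,f_t\rangle=0$. Then we may start from any $x_0$ with $d(x_0,\zeta_{t_0})\le c_1/(D^{1/2}\mu(f_{t_0},\zeta_{t_0}))$. Each $x_i$ is an approximate zero of $f_{S_i}$ with associated zero $\zeta_{S_i}$, and
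$$k\le1+C\int_{t_0}^{t_1}\mu(f_t,\zeta_t)\bigl(\|\dot f_t\|^2+D\|\dot\zeta_t\|^2\bigr)^{1/2}dt\le1+CD^{1/2}\cL.$$
\end{theorem}

\begin{proof}
(a) Suppose that $x=x_{i-1}$ is close to $\zeta_{S_{i-1}}$. For $t\in[S_{i-1},S_i]$, Lemma \ref{Zero} applies to $h=f_t-f_{S_{i-1}}$. So $f_t$ has no zero $[x+Rw]$ with $3\delta<\|w\|\le1/10$. By continuity, $\zeta_t=[x+Rb]$ with $\|b\|\le3\delta$ throughout the interval. By Proposition \ref{Step}, $x_i$ is close to $\zeta_{S_i}$.

Fix such a $t$ and represent $\zeta_t$ by $Qx$. Theorem \ref{Variation} gives a normalized frame $R_t=QRT$ of $(f_t,\zeta_t)$, with matrix $L_t$. The rotation defined by $(\zeta_t,R_t,-T^{-1}b)$ is $Q^{-1}$, and $K\|T^{-1}b\|\le3K^2\delta\le1/10$. Lemma \ref{Rotation}(a) with $r=K$, followed by (\ref{fock}), gives
\begin{align*}
|L\dot f_t(x+R\,\cdot)|_1&\le K\,|L_t\dot f_t(x+RT\,\cdot)|_K
=K\,|L_t\dot f_t(Q^{-1}(\zeta_t+R_t\,\cdot))|_K\\
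&\le2K\,|L_t\dot f_t(\zeta_t+R_t\,\cdot)|_{2K}\le2Ke^{2K^2}\varphi(f_t,\zeta_t;\dot f_t).
\end{align*}
If $S_i<t_1$, then by (\ref{rule}) the integral of the left side over $[S_{i-1},S_i]$ is at least $\delta$. So every step but the last uses up a fixed amount of $\int\varphi\,dt$.

(b) Drop the index $t$ and work in an isometric frame $J$ at $\zeta$. Then $L=(AJ)^{-1}\Delta^{-1/2}$ and $\mu=\|A^{-1}\|$. By (\ref{weyl}), $\|A\|_F\le1$. Hence $\mu\ge n^{1/2}$ and $\|E\|_F\le D\mu$. For $j\ge1$ we have $j!\binom{d_i}{j}\le d_iD^{j-1}$, so for every $h$
\begin{equation}\label{hde}
j!\,\|H_j\|_F^2\le D^{j-1}\mu^2\sum_i\|p_{ij}\|_F^2.
\end{equation}
Taking $h=f$, we find that $\gamma=\gamma(f,\zeta,J)$ satisfies
$$2D^{1/2}\le\gamma\le2D^{1/2}\mu.$$
Now take $h=\dot f$. Differentiating $f_t(\zeta_t)=0$ shows that $\|H_0\|=\|\dot\zeta\|$. The normalized frame is $J/\gamma$, so by (\ref{hde}) and (\ref{weyl})
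$$\varphi(f,\zeta;\dot f)^2=\sum_{j\ge0}j!\,\gamma^{2-2j}\|H_j\|_F^2\le4D\mu^2\|\dot\zeta\|^2+\mu^2\|\dot f\|^2.$$
The bound on $k$ follows from (a). The other assertions follow from Theorem \ref{Approx}, with $c_1=\delta/(16K)$.
\end{proof}

The proof in \cite{BezVI} starts within $O(1/(D^{3/2}\mu))$ of the zero, so the starting ball here is also larger by a factor of order $D$. An arbitrary approximate zero enters it after $O(\log\log(4D\mu))$ Newton steps.

\begin{corollary}
In Theorem \ref{Main}{\rm(b)},
$$k\le1+2C\Bigl(\frac{D}{\min d_i}\Bigr)^{1/2}\int_{t_0}^{t_1}\mu(f_t,\zeta_t)^2\|\dot f_t\|\,dt.$$
In particular, for equal degrees there is no factor depending on $D$.
\end{corollary}

\begin{proof}
We have $\|\dot\zeta\|=\|A^{-1}\Delta^{-1/2}\dot f(\zeta)\|\le\mu\|\dot f\|/(\min d_i)^{1/2}$ and $\mu\ge1$.
\end{proof}

The next theorem shows that $D^{1/2}$ cannot be improved. It allows any increasing choice of times, and asks nothing of the intermediate points.

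\begin{theorem}\label{Sharp}
For all $n$, all degrees with $D\ge2$ and all $\cL>0$, there is a path of condition length $\cL$ with the following property. Let $t_0\le S_1\le\dots\le S_k\le t_1$, $x_0=\zeta_{t_0}$ and $x_i=N_{f_{S_i}}(x_{i-1})$. If $x_k$ is an approximate zero of $f_{t_1}$ with associated zero $\zeta_{t_1}$, then
$$k\ge\tfrac19D^{1/2}\cL-4.$$
\end{theorem}

\begin{proof}
Assume $d_1=D$. Put $\epsilon=\epsilon(t)=e^{-t}$, and choose $t_0$ so that $\epsilon(t_0)=1/(Dn^{1/2})$. Let $f_t$ consist of the polynomials
$$\binom D2^{1/2}X_0^{D-2}(X_1^2-\epsilon^2X_0^2)\qquad\text{and}\qquad(d_i/n)^{1/2}X_0^{d_i-1}X_i,\quad2\le i\le n,$$
and let $\zeta_t=[1,\epsilon,0,\dots,0]$. Then $1\le\|f_t\|\le2$. The projective speed of $f_t$ is at most $\sqrt2D\epsilon^2$, and that of $\zeta_t$ is $\epsilon/(1+\epsilon^2)$. So the total speed lies between $\epsilon/2$ and $2\epsilon$. In the obvious orthonormal basis of $\zeta_t^\perp$, the map $A$ is diagonal with entries
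$$(2D-2)^{1/2}\epsilon\,(1+\epsilon^2)^{1-D/2}\qquad\text{and}\qquad n^{-1/2}(1+\epsilon^2)^{(1-d_i)/2},\quad 2\le i\le n.$$
All of them are at least $D^{1/2}\epsilon/2$. Hence $1/((2D)^{1/2}\epsilon)\le\mu\le4/(D^{1/2}\epsilon)$. By the lower bound we can choose $t_1$ so that the length is $\cL$. By the upper bound,
$$\cL\le8(t_1-t_0)/D^{1/2}.$$

Let $\epsilon\le y\le\epsilon(t_0)$ and $q=y^2-\epsilon^2$. At $(1,y,0,\dots,0)$ the Newton correction for $f_t$ is $s(-y,1,0,\dots,0)$, where $s=q/(y(2+2y^2-Dq))$. So the new point is $[1,y',0,\dots,0]$ with
$$y'=\frac{y-s}{1+sy}=y-\frac{q}{y(2-\theta)},\qquad\theta=\frac{(D-1)q}{1+y^2}.$$
Since $0\le\theta\le Dy^2\le1/2$, we have $y/3\le y'\le y$. The inequality $y'\ge\epsilon$ is equivalent to $\theta y\le y-\epsilon$. This holds because $(D-1)(y+\epsilon)y\le2Dy^2\le1$. As $\epsilon(t)$ decreases, induction gives $x_i=[1,y_i,0,\dots,0]$ with $\epsilon(S_i)\le y_i\le\epsilon(t_0)$ and $y_i\ge3^{-i}\epsilon(t_0)$.

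Make three more steps with $f_{t_1}$. They end at some $y\ge\max\{y_k/27,\epsilon(t_1)\}$. Distances along our line are differences of arctangents, and $\arctan$ has derivative in $[4/5,1]$ on $[0,1/2]$. Since $x_k$ is an approximate zero,
$$\tfrac45\bigl(y_k/27-\epsilon(t_1)\bigr)\le y_k/128.$$
So $y_k\le81\epsilon(t_1)$. Therefore $k\ge(t_1-t_0)/\ln3-4$, and $8\ln3<9$.
\end{proof}

Thus the condition length has nothing more to give in the worst case. On typical paths the balanced frames do much better, and we now show this for the linear homotopy.

A \emph{standard Gaussian} in a Hermitian space has density proportional to $e^{-\|\cdot\|^2}$. A \emph{standard pair} $(g,\zeta)$ is a standard Gaussian $g\in\cH$ together with one of its zeros, chosen uniformly. We use the following description, due to Beltr\'an and Pardo \cite{BP} (see also \cite[Section 2.2]{ABBCS}). Condition on $\zeta$ and expand $g$ at $\zeta$ as in (\ref{weyl}). Then the forms $p_{ij}$ with $j\ge2$ are independent standard Gaussians, independent of $A$, and $A$ has density proportional to $|\det A|^2e^{-\|A\|_F^2}$. In particular, $AA^*$ has the law of $ZZ^*$, where $Z$ is a standard Gaussian $n\times(n+1)$ matrix. Standard pairs can be sampled without solving any nonlinear equation \cite{BP}.

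Let $\sigma_1\le\dots\le\sigma_n$ be the singular values of $A$. Put $\nu=\sum1/\sigma_i$ and $\tau=\sum\sigma_i$.

\begin{lemma}\label{Nuclear}
For a standard pair, $\IE\nu^2\le n(1+\log_2n)^2$ and $\IE\tau^2\le n^2(n+1)$.
\end{lemma}

\begin{proof}
Delete $a-1$ rows of $Z$ to get $Z_a$. A diagonal entry of $(Z_aZ_a^*)^{-1}$ is the inverse squared distance from one row to the span of the others. That squared distance is Gamma distributed with parameter $a+1$, so the entry has mean $1/a$. By Cauchy interlacing,
$$\IE\sum_{i\ge a}\sigma_i^{-2}\le\IE\tr(Z_aZ_a^*)^{-1}\le n/a.$$
By Cauchy--Schwarz, $\sum_{a\le i<2a}1/\sigma_i$ has second moment at most $n$. Sum over $a=1,2,4,\dots$ with Minkowski's inequality. Finally, $\tau^2\le n\|A\|_F^2$.
\end{proof}

\begin{theorem}\label{Average}
Let $(f_0,\zeta_0)$ be a standard pair, let $f_1$ be an independent standard Gaussian system, and put $f_t=(1-t)f_0+tf_1$. Follow this path from $x_0=\zeta_0$ by the rule (\ref{rule}) with balanced frames, and finish with the steps of Theorem \ref{Approx}{\rm(b)}. The result is almost surely an approximate zero of $f_1$, and the expected number of Newton steps is $O(\Gamma\log^2(2n))$.
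\end{theorem}

\begin{proof}
The systems with a singular zero form a set of real codimension two, so almost surely the segment avoids them. Continuation is then a bijection between the zeros of $f_0$ and those of $f_t$. Fix $t$ and put
$$s^2=(1-t)^2+t^2,\qquad g=f_t/s,\qquad h=((1-t)f_1-tf_0)/s,\qquad\zeta=\zeta_t.$$
Then $(g,\zeta)$ is a standard pair and $h$ is an independent standard Gaussian. Since $s\dot f_t=(2t-1)g+h$ and $s^2\ge1/2$,
\begin{equation}\label{split}
\varphi(f_t,\zeta;\dot f_t)\le2\varphi(g,\zeta;g)+2\varphi(g,\zeta;h).
\end{equation}

Choose the isometry $J$ so that $AJ=U\Sigma$, with $U$ unitary and $\Sigma=\operatorname{diag}(\sigma_i)$. The law of $A$ is invariant under left multiplication by unitary matrices. So, given $\Sigma$, we may take each $u_i=U^*e_i$ to be uniform on the unit sphere. Write $\IE_\Sigma$ for expectation given $\Sigma$. We work in the balanced frame $R=J\Sigma^{-1/2}$, for which $L=\Sigma^{-1/2}U^*\Delta^{-1/2}$ and $\|R\|_F^2=\nu$. By (\ref{weyl}),
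$$H_j(w)=\sum_id_i^{-1/2}\binom{d_i}{j}^{1/2}p_{ij}(\Sigma^{-1/2}w)\,\Sigma^{-1/2}u_i,$$
where the $p_{ij}$ are independent standard Gaussians. The mean of $\|p_{ij}\circ\Sigma^{-1/2}\|_F^2$ is the sum of all monomials of degree $j$ in $1/\sigma_1,\dots,1/\sigma_n$, which is at most $\nu^j$. The mean of $\|\Sigma^{-1/2}u_i\|^2$ is $\nu/n$. Hence
\begin{equation}\label{moments}
\IE_\Sigma\,j!\,\|H_j\|_F^2\le\nu^{j+1}\,\frac1n\sum_id_i^{j-1}\qquad(j\ge0).
\end{equation}
The same bound holds for $G_j$ when $j\ge2$. Put $\bar d=\frac1n\sum d_i$ and
$$X^2=\sum_{j\ge2}j!\,(4D\nu)^{1-j}\|G_j\|_F^2,\qquad Y^2=\sum_{j\ge1}j!\,(4D\nu)^{1-j}\|H_j\|_F^2.$$
By (\ref{moments}), $\IE_\Sigma X^2\le\nu^2\bar d/D$ and $\IE_\Sigma Y^2\le2\nu^2$. Let $\gamma=\gamma(g,\zeta,R)$. By (\ref{gamma}), $\gamma^2\ge4D\nu$. Passing to the normalized frame $R/\gamma$, we get
\begin{equation}\label{phis}
\varphi(g,\zeta;g)\le n^{1/2}+X,\qquad\varphi(g,\zeta;h)\le\gamma\|H_0\|+Y.
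\end{equation}

It remains to bound $\gamma$. For $j\ge2$ we have $\|G_j\|_F^{2/(j-1)}\le4D\nu\max\{1,X^2\}$. So
$$\gamma^2\le4D\nu(1+X^2)+\nu\|E\|_F.$$
From $E=\sum_id_i(\Sigma^{-1/2}u_i)(\Sigma^{1/2}u_i)^*$ and Cauchy--Schwarz, $\IE_\Sigma\|E\|_F\le\bar d(\nu\tau)^{1/2}$. Since $D\le n\bar d$,
$$\IE_\Sigma\gamma^2\le\bar d\,\bigl(4n\nu+4\nu^3+\nu^{3/2}\tau^{1/2}\bigr).$$
Combine this with (\ref{moments}) for $j=0$. The inequalities of Cauchy--Schwarz and Young give
$$\IE_\Sigma\,\gamma\|H_0\|\le\frac\Gamma n\bigl(2n^{1/2}\nu+2\nu^2+\nu^{5/4}\tau^{1/4}\bigr)\le\frac\Gamma n\bigl(n+4\nu^2+\tau^{2/3}\bigr).$$
By Lemma \ref{Nuclear} the mean of the right side is $O(\Gamma\log^2(2n))$. As $\Gamma\ge n$, the other terms in (\ref{phis}) obey the same bound. Now integrate (\ref{split}) over $t$ and apply Theorem \ref{Main}(a).

At $t=1$ we have $\kappa\le(\nu\tau)^{1/2}$. By Lemma \ref{Nuclear} and Jensen's inequality, the final steps number $O(\log(2n))$ on average.
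\end{proof}

On a segment the left side of (\ref{rule}) is proportional to $t-S_{i-1}$, so the step size is given by a formula. It needs one singular value decomposition of order $n$, some real roots, and a linear change of the variables and equations of $f_0$ and $f_1$. That change costs $N$ times a polynomial in $n$ and $D$. The number $\kappa$ is known, up to a factor $K^2$, from the frame at the last point.

Finally we ask whether other frames could do better. The formula for $\varphi$ makes sense in any frame with $\gamma\le1$.

\begin{proposition}\label{Lower}
On the random path of Theorem \ref{Average}, define $\varphi$ by any measurable choice of frames $R_t$ with $\gamma(f_t,\zeta_t,R_t)\le1$. Then, for an absolute constant $c_2>0$,
$$\IE\int_0^1\varphi(f_t,\zeta_t;\dot f_t)\,dt\ge c_2\Bigl(\sum(d_i-1)\Bigr)^{1/2}\Bigl(\sum1/d_i\Bigr)^{1/2}.$$
If all $d_i\ge2$, this is at least $c_2\Gamma/2$.
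\end{proposition}

\begin{proof}
Fix $t$ and let $s,g,h,\zeta$ be as in the last proof. The velocity of the zero is $\dot\zeta=-s^{-2}A^{-1}\Delta^{-1/2}h(\zeta)$, and the expansion of $\dot f_t$ has constant term $-R_t^{-1}\dot\zeta$. Consider the endomorphism
$$\Theta=(Dg(\zeta)|_{\zeta^\perp})^{-1}D^2g(\zeta)(\dot\zeta,\cdot)$$
of $\zeta^\perp$. We have $R_t^{-1}\Theta R_t=2G_2(R_t^{-1}\dot\zeta,\cdot)$ and $\|G_2\|_F\le1$. Hence
$$|\tr\Theta^2|^{1/2}\le\|R_t^{-1}\Theta R_t\|_F\le2\varphi,$$
and the left side does not depend on the frame.

Condition on $\zeta$, $A$ and $h$, and take an orthonormal basis of $\zeta^\perp$ that begins with $\dot\zeta/\|\dot\zeta\|$. By (\ref{weyl}), $\Theta=\|\dot\zeta\|BW$, where $B=A^{-1}(\Delta-I)^{1/2}$. The entries of $W$ are independent complex Gaussians, of variance $2$ in the first column and $1$ elsewhere. With $V=BW$,
$$\tr V^2=\sum_iV_{ii}^2+2\sum_{i<j}V_{ij}V_{ji}.$$
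The columns of $V$ are independent and their laws are invariant under phases, so these terms are orthogonal. Also $\IE|V_{ij}|^2\ge(BB^*)_{ii}$. Hence $\IE|\tr V^2|^2\ge2\|B\|_F^4$.

A polynomial $p$ of degree at most two in Gaussian variables satisfies $\IE|p|^4=O((\IE|p|^2)^2)$ \cite[Chapter 5]{Janson}. By H\"older's inequality, $(\IE|p|^2)^{1/4}=O(\IE|p|^{1/2})$. Apply this to $\tr V^2$, and then to $\|\dot\zeta\|^2$ as a function of $h$. We find that $\IE\varphi$ is at least a constant times
$$\IE\,\|A^{-1}(\Delta-I)^{1/2}\|_F\,\|A^{-1}\Delta^{-1/2}\|_F.$$
Let $\rho_i=1/\|A^{-1}e_i\|$. As in Lemma \ref{Nuclear}, $\IE\rho_i^2=2$, so $\IE(\rho_i\rho_j)^{-1}\ge1/2$ for all $i,j$. For a real vector $a\ne0$, concavity of the square root gives $\|A^{-1}\operatorname{diag}(a)\|_F\ge\|a\|^{-1}\sum a_i^2/\rho_i$. So the last expectation is at least $\frac12\|(\Delta-I)^{1/2}\|_F\|\Delta^{-1/2}\|_F$.
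\end{proof}

Unlike Theorem \ref{Sharp}, Proposition \ref{Lower} bounds a length and not the number of steps of every Newton sequence. We do not know whether the factor $\log^2(2n)$ in Theorem \ref{Average} can be removed.

\end{document}
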